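# A short proof of the automorphy of Sym⁵(GL(2)) and of base change

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of two theorems of Dieulefait: the fifth symmetric power of a level 1 eigenform is automorphic over every totally real field, and every newform of weight at least 2 has a base change to every totally real field. Four congruences lead from any non-CM form into a space of forms on a definite quaternion algebra. In this space the fifth symmetric power is automorphic because, in characteristic 3, it is a tensor product. Base change holds because the Hecke algebra of the space has no nontrivial idempotent. The proof uses no induction on weight or level and no machine computation, and it applies without change to Hilbert modular forms.

## 1. Introduction

In [Di15] Dieulefait proved the two theorems above by joining any two newforms with a *safe chain*. This is a sequence of congruences, each of which satisfies the hypotheses of an automorphy lifting theorem in both directions. His chain has eleven steps, contains two inductions on the weight, and ends with a computer calculation in weight 44. Base change requires the further steps of [Di12].

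Other proofs of the automorphy of $\mathrm{Sym}^5$ are due to Clozel and Thorne [CT2] and to Newton and Thorne [NT], who treat all symmetric powers. Both depend on level raising on unitary groups and on residually reducible lifting theorems, and the second also on the geometry of the eigencurve. To reach an arbitrary totally real field they must still be combined with Dieulefait's base change theorem. We use none of these results, nor any result of [Di15] or its appendices.

Our chain makes no attempt to lower the level. It adds supercuspidal places, and stops after four congruences in a space $\mathcal S$ about which we prove two things.

1) *Every form in $\mathcal S$ is a base case for $\mathrm{Sym}^5$.* If $V$ has dimension 2 in characteristic 3 and $V^{(3)}$ is its Frobenius twist, then
$$\mathrm{Sym}^5V\cong \mathrm{Sym}^2V\otimes V^{(3)}.$$
Characteristic 3 is avoided in [Di15], but this representation is irreducible when the image is large. The Kim–Shahidi product makes it residually automorphic.

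2) *Any two forms in $\mathcal S$ are joined by congruences that are safe for base change.* We do not exhibit these congruences. If they did not exist, the Hecke algebra would contain a nontrivial orthogonal projection with algebraic integer entries. Such a projection is diagonal, and this is incompatible with strong approximation.

Several ideas are borrowed. The propagation of base change through congruences goes back to Hida and Maeda [HM]. Controlling residual images by a supercuspidal place is the good-dihedral method of Khare and Wintenberger [KW]; we use two wildly ramified places, so that one of them works in every characteristic. Step 1 is the base change trick of Skinner and Wiles [SW], and Lemma 3.3 is a form of Carayol's lemma [Car].

The identity in (1) is the irreducible boundary case of the decompositions used by Clozel and Thorne [CT1]. We exploit it as [Di15, §4] exploits the icosahedral identity of Kim and Wang [Kim], [W]. As for (2), Mazur [M] proved connectedness of the Hecke algebra in prime level. Dieulefait and Pacetti [DP] proposed connectedness as a route to base change, but could not ensure that the resulting congruences are safe. Our integrality argument is modelled on Kaplansky's treatment of idempotents in group rings [Kap].

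We now state the results. Let $F/K_0$ be any finite extension of totally real fields, and let $f$ be a regular algebraic cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_{K_0})$. Let $\rho$ be a $p$-adic Galois representation attached to $f$.

**Theorem 1.1.** *If $f$ has no CM, then $\mathrm{Sym}^5\rho|_{G_F}$ is attached to a regular algebraic, essentially self-dual, cuspidal automorphic representation of $\mathrm{GL}_6(\mathbb A_F)$.*

**Theorem 1.2.** *The representation $\rho|_{G_F}$ is attached to a Hilbert newform over $F$.*

For $K_0=\mathbb Q$ these contain Theorems 1.1 and 1.2 of [Di15]. Indeed, a level 1 eigenform has no CM. It also has trivial character, so the unitary normalization of its fifth symmetric power is self-dual. For general $K_0$, Theorem 1.2 appears to be new. The closest result we know is that of Dieulefait and Guillán-Rial [DGR], for five real quadratic fields.

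**Notation.** A *form* over a totally real field $K$ is a regular algebraic cuspidal automorphic representation $\pi$ of $\mathrm{GL}_2(\mathbb A_K)$. It has *CM* if $\pi\cong\pi\otimes\chi$ for some character $\chi\neq1$. Given $\iota:\overline{\mathbb Q}_p\cong\mathbb C$, we write $\rho_{\pi,\iota}$, or just $\rho_\pi$, for its Galois representation, and $\bar\rho_\pi$ for the semisimplified reduction.

We denote the cyclotomic character by $\varepsilon$ and use the normalizations of [BLGGT]. Thus a form of parallel weight 2 and trivial central character has determinant $\varepsilon^{-1}$. *Potentially Barsotti–Tate* means potentially crystalline with all Hodge–Tate weights $\{0,1\}$. *Automorphic* means attached to a regular algebraic, cuspidal, polarizable representation. Automorphy of $\mathrm{Sym}^n\rho_{\pi,\iota}|_{G_L}$ is a condition on Satake parameters, so it does not depend on $p$ or $\iota$. A *solvable* extension is a tower of cyclic extensions.

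**Definition.** A representation $\bar\rho:G_K\to \mathrm{GL}_2(\overline{\mathbb F}_p)$ is *large* if its projective image is conjugate to $\mathrm{PSL}_2(k)$ or $\mathrm{PGL}_2(k)$ for a finite field $k\subset\overline{\mathbb F}_p$ with $|k|\ge16$. The commutator subgroup of its image is then conjugate to $\mathrm{SL}_2(k)$.

## 2. The safe chain: an outline, and the results we quote

Starting from a non-CM form, we make the following moves.

1) Modulo $\ell$, after a solvable base change: pass to a weight 2 form that is Steinberg above 2 and unramified elsewhere.
2) Modulo $q$: add a wildly ramified supercuspidal place $w\mid q$.
3) Modulo $q'$: add a second such place $w'\mid q'$.
4) Modulo $t$: make the places above 2 supercuspidal.

We freely use the Jacquet–Langlands correspondence and local–global compatibility ([BLGGT, Theorem 2.1.1], [Ca]). In particular, a form of parallel weight 2 and trivial central character is potentially Barsotti–Tate at $v\mid p$ unless its component at $v$ is a twist of Steinberg.

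For potentially crystalline representations of a $p$-adic field, $r\sim r'$ means that they have the same reduction and lie on the same component of a potentially crystalline lifting ring [BLGGT, §1.4]. This is an equivalence relation. It is compatible with restriction, duals, tensor products and symmetric powers, since these operations induce maps of lifting rings.

A representation is *potentially diagonalizable* (PD) if, over some finite extension, it is $\sim$ to a sum of crystalline characters. Crystalline representations in the Fontaine–Laffaille range are PD [BLGGT, Lemma 1.4.3]. For odd $p$, so are potentially Barsotti–Tate representations [GK, Lemma 4.4.1].

In the following statements $L$ is totally real. All global representations are unramified almost everywhere.

**(A) Solvable extensions** ([CHT, Lemma 4.1.2], [BLGGT, Lemma 2.2.2]). There is a totally real solvable Galois extension of $L$ with prescribed finite Galois completions above finitely many finite places. A polarized representation that stays irreducible over a totally real or CM solvable extension is automorphic if and only if its restriction is.

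**(B) Large images** ([Dim, Proposition 3.8]). If $\pi$ has no CM, then $\bar\rho_\pi$ is large for all sufficiently large $p$.

**(C) Change of weight** ([BLGGT, Theorem 4.2.1], applied over a suitable CM quadratic extension). Let $p\geq2(n+1)$. Let $r,r':G_L\to \mathrm{GSp}_n(\overline{\mathbb Q}_p)$ have totally odd multipliers, and be PD with distinct Hodge–Tate weights above $p$. Suppose that they have the same reduction, and that it is irreducible on $G_{L(\zeta_p)}$. If $r$ is automorphic, so is $r'$.

**(D) Weight 2, odd $p$** ([BD, Théorème 3.2.2], based on work of Kisin, Gee and Barnet-Lamb–Gee–Geraghty). Let $\bar\rho$ come from a form over $L$ and have determinant $\bar\varepsilon^{-1}$. Suppose that $\bar\rho|_{G_{L(\zeta_p)}}$ is irreducible and, if $p=5$, that its projective image is not $\mathrm{PSL}_2(\mathbb F_5)$.

(i) Every lift with determinant $\varepsilon^{-1}$ that is potentially Barsotti–Tate above $p$ is automorphic.

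(ii) Let $\Sigma$ be a finite set of finite places containing those above $p$ and those where $\bar\rho$ ramifies. For $v\in\Sigma$ let $\rho_v$ be a local lift with determinant $\varepsilon^{-1}$, potentially Barsotti–Tate if $v\mid p$. Then some lift as in (i) is unramified outside $\Sigma$ and has the inertial type and monodromy of $\rho_v$ at each $v\in\Sigma$.

**(E) Weight 2, $p=2$** ([K, Theorem 0.9]). Let $\rho:G_L\to\mathrm{GL}_2(\overline{\mathbb Q}_2)$ have determinant $\varepsilon^{-1}$. Suppose that at each place above 2 it is potentially Barsotti–Tate and not potentially ordinary. If $\bar\rho$ comes from a form over $L$ and has non-solvable image, then $\rho$ is automorphic.

The results needed only in characteristic 3 are stated in Section 4. We also need a familiar observation.

**Lemma 2.1.** *A large representation $\bar\rho$ of $G_K$ stays large over a finite extension $K'$ in each of these cases:*

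*(i) $K'/K$ is solvable;*

*(ii) $p$ is odd, $\bar\rho$ is totally odd and $K'$ is totally real;*

*(iii) $K'/K$ is unramified above a place $w$ for which $\bar\rho(I_w)$ is not scalar.*

*Proof.* A nontrivial normal subgroup of $\mathrm{PSL}_2(k)$ or $\mathrm{PGL}_2(k)$ contains $\mathrm{PSL}_2(k)$. In case (i), apply this to each cyclic step. In the other cases, apply it to the Galois closure of $K'/K$. Its absolute Galois group contains a complex conjugation in case (ii), and $I_w$ in case (iii). ∎

## 3. The four steps of the safe chain

Fix $F/K_0$ and a non-CM form $f$ over $K_0$. Each auxiliary choice below depends on $f$ only through a requirement that a prime, a set of places or a field be large enough. We may therefore treat two forms at once with the same choices, as we shall do in Section 5.

### 3.1. Step 1

By (B), choose a prime $\ell\ge17$, unramified in $K_0$, such that $\bar\rho=\bar\rho_f$ is large modulo $\ell$ and $\rho_f$ is Fontaine–Laffaille above $\ell$. Let $\Sigma$ consist of the places above $2\ell$ and those where $f$ ramifies. There is a totally real solvable extension $K/K_0$ such that:

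(a) $\det\bar\rho=\bar\varepsilon^{-1}$ on $G_K$;

(b) $\bar\rho$ is trivial on $G_{K_v}$ for every $v$ above $\Sigma$;

(c) all places above 2 have the same norm $N=2^m$, and $8\mid m$;

(d) the number of places dividing $2\infty$ is even.

For (a), adjoin the field cut out by the totally even character $\bar\varepsilon\det\bar\rho$. For (b) and (c), apply (A), taking all completions above 2 isomorphic to one sufficiently large Galois extension of $\mathbb Q_2$. For (d), finish with a totally real quadratic extension in which the places above 2 split.

By (a) and (b), $\bar\varepsilon$ is trivial at every $v$ above $\Sigma$. If such a $v$ is prime to 2, take the local lift $1\oplus\varepsilon^{-1}$. If $v\mid2$, take the dual of the $\ell$-adic Tate module of the Tate curve with parameter $\varpi_v^{\ell}$, whose $\ell$-torsion is rational over $K_v$.

Now (D)(ii) gives a form $\pi_1$ over $K$ with $\bar\rho_{\pi_1}\cong\bar\rho|_{G_K}$. It has parallel weight 2 and trivial central character. It is an unramified twist of Steinberg above 2, and unramified elsewhere. In particular it has no CM.

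Fix a prime $t\mid N+1$. The element $2^{m/8}$ has order 16 modulo $t$, so $t\ge17$.

### 3.2. Step 2

Choose a prime $q>\max(t,36^{[K:\mathbb Q]})$ that splits completely in $K$ and is unramified in $FK$, such that $\bar\rho_{\pi_1}$ is large modulo $q$. Fix a place $w\mid q$ of $K$.

Let $J_q\subset\mathrm{GL}_2(\mathbb Z_q)$ be the group of matrices that are upper unipotent modulo $q$. For $a\in\mathbb Z_q^\times$, put $E_a=\mathbb Q_q(\sqrt{aq})$ and define a character of $J_q$ of order $q$ by
$$\psi_a\begin{pmatrix}x&b\\ qc&y\end{pmatrix}=\zeta_q^{\,b+c/a}.$$
This is the character of the ramified simple stratum of level one defined by $\left(\begin{smallmatrix}0&1\\ aq&0\end{smallmatrix}\right)^{-1}$. An irreducible representation of $\mathrm{GL}_2(\mathbb Q_q)$ containing $\psi_a$ is therefore supercuspidal. Its Langlands parameter is induced from a character $\theta$ of $E_a^\times$ that is trivial on $1+\mathfrak p_{E_a}^2$ but not on $1+\mathfrak p_{E_a}$ [BH, §§15, 19, 34].

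**Lemma 3.1.** *Let $\pi$ be a form over $K$ such that $\pi_w$ contains $\psi_a$. Let $\bar\rho_\pi$ be taken in any characteristic $p\ne q$. Then $\bar\rho_\pi|_{I_w}$ is irreducible, and its projective image has an element of order $q$. Either $\bar\rho_\pi$ is large, or it is induced from a quadratic extension $M/K$ with $M\otimes_K K_w\cong E_a$.*

*Proof.* Conjugation in $E_a$ acts by inversion on $(1+\mathfrak p_{E_a})/(1+\mathfrak p_{E_a}^2)$. So wild inertia acts through the two characters $\theta^{\pm1}$ of order $q$, and these remain distinct of order $q$ modulo $p$. The stabilizer of either eigenline in $G_{K_w}$ is $G_{E_a}$. Since $E_a$ is ramified, $I_w$ exchanges the two lines. This proves the first assertion.

As $q\geq 17$, Dickson's classification leaves two cases. In the first, the projective image is $\mathrm{PSL}_2(k)$ or $\mathrm{PGL}_2(k)$. Then $q$ divides $|k|\pm1$, so $\bar\rho_\pi$ is large. In the second, $G_K$ permutes two lines, each with stabilizer $G_M$ for a quadratic extension $M$. Wild inertia is a pro-$q$ group, so it fixes both lines, which must be its eigenlines. Hence $G_M\cap G_{K_w}=G_{E_a}$. ∎

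By (d), there is a quaternion algebra $D$ over $K$ ramified exactly at the places dividing $2\infty$. Let $\mathbf G$ be the group of finite adelic points of $D^\times$, and let $Z$ be its centre. Let $U=\prod U_v$, where $U_w=J_q$ and every other $U_v$ is the unit group of a maximal order. In Step 3 we shall shrink $U$ at one more place prime to $6q$; this affects none of the proofs below.

All characters $\psi$ of $U$ that we use are trivial on $U\cap Z$ and supported at the places above 2 and the auxiliary places. Put
$$\mathcal S(U,\psi)=\{\phi:D^\times\backslash\mathbf G\to\mathbb C\ :\ \phi(gzu)=\psi(u)\phi(g)\text{ for } z\in Z,\ u\in U\}.$$
At the remaining places the usual Hecke operators $T_v$ act on this space. They commute, and they are self-adjoint because $Z$ acts trivially.

If $\psi|_{U_w}=\psi_a$, no character of $\mathbf G$ occurs in $\mathcal S(U,\psi)$, since $\psi_a$ is nontrivial on unipotent matrices. Every eigensystem then belongs to a form of parallel weight 2 and trivial central character. We say that this form *occurs* in the space.

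Fix $v_0\mid3$, and write $U_{v_0}\left(\begin{smallmatrix}\varpi&0\\0&1\end{smallmatrix}\right)U_{v_0}=\coprod_i h_iU_{v_0}$, where $\varpi$ is a uniformizer at $v_0$. Thus $T_{v_0}\phi(g)=\sum_i\phi(gh_i)$.

**Lemma 3.2.** *If $\gamma\in D^\times$ and $g\in\mathbf G$ satisfy $\gamma gh_i\in gh_jZU$, then $\gamma\in K^\times$ and $i=j$.*

*Proof.* Let $x=\operatorname{trd}(\gamma)^2/\operatorname{nrd}(\gamma)$. We have $g^{-1}\gamma g\in Zh_jUh_i^{-1}$. Hence $x$ is integral away from $v_0$, has valuation at least $-2$ at $v_0$, and is congruent to 4 modulo $w$. Since $D$ is definite, all conjugates of $x$ lie in $[0,4]$.

So $9(4-x)$ is an algebraic integer whose norm is divisible by $q$ and lies between $0$ and $36^{[K:\mathbb Q]}<q$. It follows that $x=4$. Then $(\gamma-\operatorname{trd}(\gamma)/2)^2=0$, and $\gamma\in K^\times$. Now $h_i\in h_jK_{v_0}^\times U_{v_0}$, and comparing valuations of determinants gives $i=j$. ∎

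Taking $i=j$ shows that $D^\times/K^\times$ acts freely on $\mathbf G/ZU$. So for each $g$ there is a unique $\phi_g\in\mathcal S(U,\psi)$ supported on $D^\times gZU$ with $\phi_g(g)=1$. These double cosets all have the same volume. As $g$ runs through representatives for them, the $\phi_g$ therefore form an orthonormal basis. In this basis the entries of $T_v$ are sums $\sum\psi(u)$, over finite lists of elements $u\in U$ that do not depend on $\psi$.

**Lemma 3.3.** *Suppose that $\psi'/\psi$ has $p$-power order and that $\psi'|_{U_w}=\psi_a$. Every form occurring in $\mathcal S(U,\psi)$ is congruent, modulo any given prime above $p$, to a form occurring in $\mathcal S(U,\psi')$.*

*Proof.* The two matrices of each $T_v$ are congruent modulo that prime. Apply the Deligne–Serre lifting lemma [DS, Lemme 6.11]. ∎

The form $\pi_1$ occurs in $\mathcal S(U,1)$. Let $\psi^w$ be the character $\psi_1$ of $U_w$. Lemma 3.3 gives a form $\pi_2$ in $\mathcal S(U,\psi^w)$ congruent to $\pi_1$ modulo $q$. It is still a twist of Steinberg above 2, so it has no CM.

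### 3.3. Step 3

Let $H$ be the compositum of the finitely many quadratic extensions of $K$ that are unramified outside $6tq\infty$. Choose a prime $q'>q$ that splits completely in $H$ and is unramified in $FK$, such that $\bar\rho_{\pi_2}$ is large modulo $q'$. Fix $w'\mid q'$.

The field $K_{w'}=\mathbb Q_{q'}$ has two ramified quadratic extensions. At most one of them is the completion of a quadratic extension of $K$ unramified outside $6tqw'\infty$. For if $M$ and $M'$ gave both, the third quadratic subextension of $MM'$ would be inert at $w'$. It would then lie in $H$, where $w'$ splits. Choose $a'\in\mathbb Z_{q'}^\times$ such that $\mathbb Q_{q'}(\sqrt{a'q'})$ is *not* such a completion.

Shrink $U_{w'}$ to $J_{q'}$, and let $\psi^{w'}$ be its character $\psi_{a'}$. Lemma 3.1, applied at $w'$, gives:

> $(*)$ If a form $\pi$ is unramified outside $2ww'$ and $\pi_{w'}$ contains $\psi^{w'}$, then $\bar\rho_\pi$ is large in characteristics $2$, $3$ and $t$.

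Indeed, in these characteristics an inducing field $M$ would be unramified outside $6tqw'\infty$.

Lemma 3.3 gives a form $\pi_3$ in $\mathcal S(U,\psi^w\psi^{w'})$ congruent to $\pi_2$ modulo $q'$.

### 3.4. Step 4

For each $v\mid2$, choose a character of order $t$ of the quotient $\mathbb F_{N^2}^\times$ of $U_v=\mathcal O_{D_v}^\times$. Since $t\nmid 2(N-1)$, it is trivial on $\mathcal O_{K_v}^\times$ and does not factor through the reduced norm. An irreducible representation of $D_v^\times$ containing it has dimension greater than one, so it corresponds to a supercuspidal representation of $\mathrm{GL}_2(K_v)$.

From now on, let $\psi$ be the product of these characters with $\psi^w\psi^{w'}$, and put
$$\mathcal S=\mathcal S(U,\psi).$$
Every form occurring in $\mathcal S$ is supercuspidal at the places dividing $2ww'$ and unramified elsewhere. Lemma 3.3 gives a form $\pi_4$ in $\mathcal S$ congruent to $\pi_3$ modulo $t$. This completes the chain.

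**Proposition 3.4.** *Let $L\supset K$ be totally real and let $n\in\{1,5\}$. Then $\mathrm{Sym}^n\rho_f|_{G_L}$ is automorphic if and only if $\mathrm{Sym}^n\rho_{\pi_4}|_{G_L}$ is.*

*Proof.* The four congruences have characteristics $p=\ell,q,q',t$, all at least 17. The residual representation is large in the first three by the choice of the prime, and in the last by $(*)$. By Lemma 2.1 it stays large over $L(\zeta_p)$, so its $n$-th symmetric power is irreducible there.

Above $p$, both sides are Fontaine–Laffaille or potentially Barsotti–Tate. Their $n$-th symmetric powers over $L$ are therefore PD with distinct Hodge–Tate weights. They are also symplectic with totally odd multiplier. So (C) applies to each congruence in both directions. ∎

## 4. The base case for Sym⁵: characteristic 3

A finite irreducible subgroup $\Gamma\subset\mathrm{GL}(W)$, with $W$ a vector space over $\overline{\mathbb F}_3$, is *adequate* if
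$$H^1(\Gamma,\overline{\mathbb F}_3)=H^1(\Gamma,\operatorname{End}(W)/\overline{\mathbb F}_3)=0$$
and the semisimple elements of $\Gamma$ span $\operatorname{End}(W)$. This is the extended definition of [Th] and [GHT], which allows 3 to divide $\dim W$. A group with an adequate subgroup of index 2 is adequate, because restriction is injective on cohomology.

Let $E$ be an imaginary CM field with $\zeta_3\notin E$ and $[E^+:\mathbb Q]$ even. Assume that $E/E^+$ is unramified at all finite places and split above 3. Call an $n$-dimensional 3-adic representation $r$ of $G_E$ *admissible* if $r^c\cong r^\vee\varepsilon^{1-n}$, it is unramified outside 3, and it is crystalline with distinct Hodge–Tate weights above 3. We quote four results.

**(F) Adequacy** ([GHT, Corollary 9.4]). If $|k|\ge27$ is a power of 3, every nontrivial irreducible $\overline{\mathbb F}_3$-representation of $\mathrm{SL}_2(k)$ has adequate image.

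**(G) Prescribed lifts** ([BLGG, Theorem A.4.1]). Let $s$ be two-dimensional, admissible, automorphic and PD above 3, with $\bar s(G_{E(\zeta_3)})$ adequate. For one place $v$ in each conjugate pair above 3, let $s_v$ be a crystalline PD lift of $\bar s|_{G_{E_v}}$ with distinct Hodge–Tate weights. Then $\bar s$ has an admissible automorphic lift $s'$ with $s'|_{G_{E_v}}\sim s_v$ for these $v$.

**(H) Minimal lifting** ([Th, Theorem 5.1 and Corollary 7.3]). Let $r,r'$ be admissible with the same reduction, and let $\bar r(G_{E(\zeta_3)})$ be adequate. Suppose that $r|_{G_{E_v}}\sim r'|_{G_{E_v}}$ for all $v\mid3$. If $r$ is automorphic, so is $r'$.

**(I) Functorial products** ([GJ], [KS], [RW]). Let $\Pi,\Pi'$ be non-dihedral cuspidal representations of $\mathrm{GL}_2(\mathbb A_E)$. Then $\mathrm{Sym}^2\Pi\boxtimes\Pi'$ is an automorphic representation of $\mathrm{GL}_6(\mathbb A_E)$. It is cuspidal unless $\mathrm{Sym}^2\Pi$ is a twist of $\mathrm{Sym}^2\Pi'$.

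**Proposition 4.1.** *Let $\pi$ be a form over a totally real field $L$, of parallel weight 2 and trivial central character, with no component that is a twist of Steinberg. Let $\rho$ be a 3-adic representation attached to $\pi$. If $\bar\rho$ is large, then $\mathrm{Sym}^5\rho$ is automorphic.*

*Proof.* The representation $\rho$ is PD above 3 and potentially unramified elsewhere. By (A), there is a totally real solvable extension $L'/L$ over which $\rho$ is unramified outside 3 and has the following property at each $v\mid 3$: it is crystalline with trivial reduction, and
$$\rho|_{G_{L'_v}}\sim\alpha_v\oplus\beta_v$$
for crystalline characters $\alpha_v,\beta_v$.

Take distinct primes $d,d'\equiv11\pmod{12}$ that are unramified in $L'$. Then $E=L'(\sqrt{-d},\sqrt{-d'})$ satisfies the conditions above. We now restrict $\rho$ to $G_E$. It is admissible and automorphic, and $\bar\rho$ is large over $E(\zeta_3)$ by Lemma 2.1.

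*The residual representation.* Let $\bar\rho^{(3)}$ be obtained by cubing the matrix entries of $\bar\rho$. It is realized on the span of $X^3$ and $Y^3$ in $\mathrm{Sym}^3\bar\rho$. The products of $X^2,XY,Y^2$ with $X^3,Y^3$ are exactly the six monomials of degree 5. Hence multiplication of polynomials is an isomorphism
$$\mathrm{Sym}^2\bar\rho\otimes\bar\rho^{(3)}\ \cong\ \mathrm{Sym}^5\bar\rho. \tag{1}$$
On $G_{E(\zeta_3)}$ the determinant of $\bar\rho$ is trivial. So, after conjugation, its image contains $\mathrm{SL}_2(k)$ with index at most 2, where $|k|\geq27$. By Steinberg's tensor product theorem, (1) is irreducible on $\mathrm{SL}_2(k)$. By (F), both $\bar\rho^{(3)}$ and $\mathrm{Sym}^5\bar\rho$ have adequate image on $G_{E(\zeta_3)}$.

*A lift of the second factor.* Let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}_3/\mathbb Q_3)$ lift $x\mapsto x^3$. Then $\sigma\circ\rho$ lifts $\bar\rho^{(3)}$ and comes from a Galois conjugate of $\pi$. Let $\omega$ be the quadratic character lifting $\bar\varepsilon$. Apply (G) to
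$$s=(\sigma\circ\rho)\otimes\omega,\qquad s_v=(\alpha_v^3\oplus\beta_v^3)\otimes\varepsilon .$$
This is allowed: $s$ is Barsotti–Tate, hence PD, and both $s|_{G_{E_v}}$ and $s_v$ have trivial reduction. Put $\tau=s'\otimes\varepsilon^{-1}$. Then, at the chosen places $v$,
$$\bar\tau\cong\bar\rho^{(3)},\qquad \tau^c\cong\tau^\vee\varepsilon^{-3},\qquad \tau|_{G_{E_v}}\sim\alpha_v^3\oplus\beta_v^3 .$$

*Comparison.* Put $r=\mathrm{Sym}^2\rho\otimes\tau$. It is unramified outside 3 and satisfies $r^c\cong r^\vee\varepsilon^{-5}$. By (1), it has the same reduction as $\mathrm{Sym}^5\rho$. At the chosen places,
$$r|_{G_{E_v}}\ \sim\ (\alpha_v^2\oplus\alpha_v\beta_v\oplus\beta_v^2)\otimes(\alpha_v^3\oplus\beta_v^3)\ =\ \bigoplus_{i=0}^5\alpha_v^{5-i}\beta_v^{i}\ \sim\ \mathrm{Sym}^5\rho|_{G_{E_v}}.$$
Conjugate self-duality gives $r\sim \mathrm{Sym}^5\rho$ at the conjugate places too. In particular, both representations are admissible.

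Let $\Pi$ and $\Pi'$ be the conjugate self-dual cuspidal representations corresponding to $\rho$ and $s'$. They are not dihedral, since their residual representations are large. Their archimedean exponents are $\pm\frac12$ and $\pm\frac32$ respectively, so their symmetric squares are not twists of each other. By (I), $\mathrm{Sym}^2\Pi\boxtimes\Pi'$ is cuspidal. It is conjugate self-dual with exponents $\pm\frac12,\pm\frac32,\pm\frac52$, hence regular algebraic, and its Galois representation is $r$.

By (H), $\mathrm{Sym}^5\rho$ is automorphic over $E$. By (A), it is automorphic over $L$. ∎

By $(*)$, the proposition applies to $\pi_4$ over $K$. Together with Proposition 3.4 and (A), this already proves Theorem 1.1 for $F=K_0$.

## 5. Application to base change

### 5.1. The last space is connected

Let $\mathcal A$ be the finite set of forms occurring in $\mathcal S$. By $(*)$, none of them has CM. Call two of them *congruent* if their eigenvalues for the operators $T_v$, $v\nmid 2ww'$, agree modulo some prime of $\overline{\mathbb Q}$.

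**Proposition 5.1.** *Any two forms in $\mathcal A$ are joined by a sequence of congruences within $\mathcal A$.*

*Proof.* Suppose not. Then $\mathcal A=\mathcal A'\sqcup\mathcal A''$, where both parts are nonempty and no form in one is congruent to a form in the other.

Let $\mathcal O\subset\mathbb C$ be the ring of integers of a number field containing all the eigenvalues and the values of $\psi$. Let $\mathbb T\subset\operatorname{End}(\mathcal S)$ be the $\mathcal O$-algebra generated by the $T_v$. Each $\pi\in\mathcal A$ gives a surjection $\mathbb T\to\mathcal O$. If a maximal ideal contains the kernels for two forms, those forms are congruent. Hence the intersection of the kernels over $\mathcal A'$ and the intersection over $\mathcal A''$ are coprime ideals. So some $e\in\mathbb T$ acts as 1 on the forms in $\mathcal A'$ and as 0 on those in $\mathcal A''$.

*The matrix of $e$ is diagonal.* In the orthonormal basis $(\phi_g)$, the entries $e_{xy}$ lie in $\mathcal O$. As a polynomial in commuting self-adjoint operators, the idempotent $e$ is normal, so it is an orthogonal projection. Therefore
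$$e_{xx}=\sum_y|e_{xy}|^2\in[0,1]. \tag{2}$$
An automorphism $\sigma$ of $\mathbb C$ carries the matrix of $T_v$ on $\mathcal S(U,\psi)$ to its matrix on $\mathcal S(U,\sigma\circ\psi)$, which is again Hermitian. So $\sigma(e)$ is also an orthogonal projection. All conjugates of the algebraic integer $e_{xx}$ thus lie in $[0,1]$. If $e_{xx}\neq0$, their product is a positive integer, so $e_{xx}=1$. In either case (2) shows that $e_{xy}=0$ for $y\ne x$.

Thus $e$ is multiplication by a function $\delta:D^\times\backslash\mathbf G/ZU\to\{0,1\}$.

*The function $\delta$ factors through the reduced norm.* Fix $g\in\mathbf G$ and an index $i$, and let $\phi=\phi_{gh_i}$. By Lemma 3.2 the points $gh_j$ lie in distinct double cosets, so $T_{v_0}\phi(g)=1$. Evaluating $eT_{v_0}\phi=T_{v_0}e\phi$ at $g$ gives
$$\delta(g)=\delta(gh_i).$$
The $h_i$ and $U_{v_0}$ generate $\mathrm{GL}_2(K_{v_0})$, so $\delta$ is right invariant under this group.

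Let $\mathbf G^1$ and $D^1$ be the subgroups of reduced norm one. The locally constant function $\delta$ is left invariant under $D^1$ and under the normal subgroup $\mathrm{SL}_2(K_{v_0})$ of $\mathbf G$. By strong approximation, their product is dense in $\mathbf G^1$. Hence $\delta$ is a function on the finite abelian group $\mathbf G/D^\times\mathbf G^1ZU$. We may therefore write
$$\delta=\sum_\chi c_\chi\,(\chi\circ\operatorname{nrd})$$
with distinct finite order Hecke characters $\chi$ of $K$.

*The function $\delta$ is constant.* Let $\phi\ne0$ be an eigenvector belonging to some $\pi\in\mathcal A'$. Since $\pi$ has no CM, the vectors $(\chi\circ\operatorname{nrd})\phi$ belong to distinct forms $\pi\otimes\chi$. They are therefore linearly independent. The equation $\delta\phi=\phi$ now gives $\delta=1$. So $e=1$ and $\mathcal A''$ is empty, a contradiction. ∎

### 5.2. Every congruence in the last space is safe

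Put $L=FK$.

**Proposition 5.2.** *If $\rho_\pi|_{G_L}$ is automorphic for one $\pi\in\mathcal A$, then it is automorphic for every $\pi\in\mathcal A$.*

*Proof.* By Proposition 5.1, it suffices to pass from $\pi$ to a form $\pi'\in\mathcal A$ congruent to it in some characteristic $p$. Let $\bar\rho$ be their common residual representation; its restriction to $G_L$ comes from a form over $L$. Whatever $p$ is, $\rho_{\pi'}$ has determinant $\varepsilon^{-1}$ and is potentially Barsotti–Tate above $p$.

Suppose that $p$ is odd. One of the places $w,w'$ is prime to $p$, and $L(\zeta_p)/K$ is unramified above it. So $G_{L(\zeta_p)}$ contains its inertia group. By Lemma 3.1, $\bar\rho|_{G_{L(\zeta_p)}}$ is irreducible, and its projective image has an element of order $q$ or $q'$. Hence (D)(i) applies.

Suppose that $p=2$. By $(*)$ and Lemma 2.1(iii), $\bar\rho|_{G_L}$ is large, so its image is not solvable. Let $v\mid2$. If $\rho_{\pi'}$ became ordinary over a finite Galois extension of $K_v$, it would have a unique line fixed pointwise by the inertia group of that extension. This line would be stable under $G_{K_v}$, which is impossible because $\pi'_v$ is supercuspidal. Hence (E) applies. ∎

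### 5.3. An elliptic curve as base case

Let $\mathcal E$ be the non-CM curve $y^2+y=x^3-x^2$. Its mod 3 representation has projective image $\mathrm{PGL}_2(\mathbb F_3)\cong S_4$ [Se, §5.5]. Complex conjugation maps to a transposition, and the conjugates of a transposition generate $S_4$. So the projective image is still $S_4$ over any totally real field, and it contains $A_4$ after adjoining $\zeta_3$.

An elliptic curve over a totally real field is modular if its mod 3 representation is absolutely irreducible after adjoining $\zeta_3$. This is [FLS, Theorem 3], a consequence of Langlands–Tunnell and (D). Hence $\mathcal E$ is modular over every totally real field.

*Proof of Theorem 1.2.* If $f$ has CM, then $\rho$ is induced from an algebraic Hecke character of a CM quadratic extension $M/K_0$. Its restriction to $G_F$ is induced from $MF$, and is automorphic by automorphic induction.

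Otherwise, let $f_0$ be the form over $K_0$ attached to $\mathcal E$. Run Section 3 for $f$ and $f_0$ together. The two chains end at forms $\pi_4$ and $\pi_4^0$ in the same space $\mathcal S$.

Since $\mathcal E$ is modular over $L=FK$, Proposition 3.4 with $n=1$ shows that $\rho_{\pi_4^0}|_{G_L}$ is automorphic. By Proposition 5.2, so is $\rho_{\pi_4}|_{G_L}$. By Proposition 3.4 again, so is $\rho_f|_{G_L}$. Finally $L/F$ is solvable, so (A) gives automorphy over $F$. ∎

## 6. Base change for Sym⁵

*Proof of Theorem 1.1.* Construct the chain from $f$ to $\pi_4$, and put $L=FK$. By Theorem 1.2, $\pi_4$ has a base change to $L$. This form has parallel weight 2 and trivial central character. None of its components is a twist of Steinberg, because the same is true of $\pi_4$. Its residual representations in characteristic 3 are large, by $(*)$ and Lemma 2.1(ii).

By Proposition 4.1, $\mathrm{Sym}^5\rho_{\pi_4}|_{G_L}$ is automorphic. By Proposition 3.4 with $n=5$, so is $\mathrm{Sym}^5\rho_f|_{G_L}$. The $\ell$-adic representation $\mathrm{Sym}^5\rho_f|_{G_L}$ is irreducible, since its reduction is. As $L/F$ is solvable, (A) shows that $\mathrm{Sym}^5\rho_f|_{G_F}$ is automorphic. ∎

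## 7. Final comments

Proposition 5.1 gives no control over the characteristics of its congruences. This is the reason for having two auxiliary places, and it is also why we use these congruences only in dimension 2, where lifting theorems exist for every $p$. The six-dimensional representations meet only the five primes $\ell,q,q',t$ and $3$.

Step 4 serves both halves of the proof. It excludes the potentially ordinary case from Kisin's 2-adic theorem. It also removes all monodromy, so that a minimal lifting theorem suffices in characteristic 3.
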